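\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[centering]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Kum}{\mathrm{Kum}}

\begin{document}
\title[Density of rational curves]{The density of rational curves on known hyper-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

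\begin{abstract}
We prove that rational curves are dense in the Euclidean topology on every complex projective K3 surface, as conjectured by Chen and Lewis. The same holds, with uniruled divisors in place of curves, on every projective hyper-K\"ahler manifold of $\mathrm{K3}^{[n]}$, $\Kum_n$, OG10 or OG6-type whose Picard number is not maximal. The curves are glued from spheres that are holomorphic on a nearby Lagrangian fibered manifold, but only approximately holomorphic on the given one.
\end{abstract}
\maketitle

\section{Introduction}
A complex projective K3 surface contains a rational curve \cite{MM}, and in fact infinitely many \cite{CGL}. The union of these curves is therefore Zariski dense. This does not say that they visit every part of the underlying four-manifold. Chen and Lewis \cite{CL} conjectured that they do: the union should be dense in the Euclidean topology. They proved this for the surfaces in a countable intersection of dense open subsets of each moduli space. Such a Baire argument gives no information about a prescribed surface of Picard number one, for instance one defined over $\QQ$.

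The question makes sense for any projective hyper-K\"ahler manifold $X$. Since $X$ is not uniruled, a family of rational curves sweeps out at most a divisor, and one asks whether these divisors are dense. The goal of this paper is to answer both questions without assuming that $X$ is general in its moduli space.

\begin{theorem}\label{thm:main}
Let $X$ be either
\begin{enumerate}
\item a complex projective K3 surface, or
\item a projective hyper-K\"ahler manifold of $\mathrm{K3}^{[n]}$, $\Kum_n$, OG10 or OG6-type with Picard number $\rho(X)<b_2(X)-2$.
\end{enumerate}
Then every nonempty Euclidean open subset of $X$ meets a uniruled divisor. In particular, the union of the rational curves in $X$ is dense in the Euclidean topology.
\end{theorem}

The first item settles the conjecture of Chen and Lewis. The second includes all projective manifolds of known type and Picard number one. In dimension at least four, we do not treat the countably many manifolds of maximal Picard number. We also make no claim about hypothetical further deformation types.

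\begin{remark}
Earlier results mostly concern Zariski density. For K3 surfaces it was obtained in successive cases by Bogomolov--Tschinkel \cite{BT}, Bogomolov--Hassett--Tschinkel \cite{BHT} and Li--Liedtke \cite{LL}, and in general by Chen--Gounelas--Liedtke \cite{CGL}. The last three papers pass through positive characteristic. In higher dimension, Charles--Mongardi--Pacienza \cite{CMP} constructed uniruled divisors using Ran's deformation theory \cite{Ran}, and Beri--Mongardi--Pacienza \cite{BMP} produced infinitely many on general members of certain families. We are not aware of a previous Euclidean density theorem for higher-dimensional manifolds of Picard number one. Approximation by entire curves on K3 surfaces is the subject of \cite{OA}, which we do not use.
\end{remark}

The proof has two ingredients. The first is a model manifold $Y$ with Lagrangian fibrations and fiberwise translations of infinite order. By Verbitsky's ergodicity theorem, $X$ is isomorphic in many ways to an arbitrarily small deformation of $Y$. This way of transporting geometry comes from \cite{Ver15,KLV}. The translations, whose dynamics was studied in \cite{AV23,AC}, supply many chains of rational curves on $Y$. Deforming such chains is also the idea behind \cite{BHT,CL}.

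The second ingredient is a gluing construction that is uniform in the length of the chain. A sphere in $Y$ does not survive on $X$, because the symplectic form has a small nonzero period on it. But that period can be passed to the next sphere as a \emph{flux} through a thin neck. We join long chains coming from several identifications of $X$, and arrange that the total period is zero. Projectivity is what makes this cancellation possible.

\subsection{Structure of the paper}
Section~\ref{sec:gluing} contains the local gluing theory. In Section~\ref{sec:model} we choose $Y$ and identify $X$ with its deformations. Section~\ref{sec:routes} constructs the chains on $Y$, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}.

\subsection{Notation and conventions}
Hyper-K\"ahler manifolds are compact and irreducible, of dimension $2n\ge2$. We write $(\Lambda,q)$ for the Beauville--Bogomolov lattice of $X$ and view curve classes in $\Lambda_\QQ$. For K3 surfaces and the four known types, $\Lambda$ is even, contains three orthogonal hyperbolic planes, and has rank at least $7$. All marked manifolds lie in the connected component of $X$, whose monodromy group is $\Mon$. We use the following results.
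\begin{enumerate}
\item[(T)] The period map is surjective, and $\Mon$ has finite index in $\mathrm O(\Lambda)$. A parallel transport operator that preserves Hodge structures and takes a K\"ahler class to a K\"ahler class is induced by an isomorphism \cite{Ver13,Mar}.
\item[(K)] A class in the positive cone is K\"ahler if it is positive on all rational curves \cite{Bou}. There is a constant $C_0$, depending only on the deformation type, such that the K\"ahler cone is the whole positive cone when $\NS$ has no vector with $-C_0\le q<0$ \cite{AV17}.
\item[(L)] A nonzero nef isotropic line bundle defines a Lagrangian fibration (see \cite{EM} for the general statement). The fibration deforms together with the line bundle \cite{Mat}.
\end{enumerate}

\section{Gluing with small flux}\label{sec:gluing}
The aim of this section is to smooth a finite chain of spheres on a deformation where the spheres themselves do not exist. The results are Propositions~\ref{prop:route} and~\ref{prop:tripod}.

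Let $Y$ be a hyper-K\"ahler manifold with symplectic form $\sigma$. Let $\mathcal Y\to T$ be the universal deformation of the pair $(Y,\sigma)$. Thus $T$ is a neighborhood of $o=[\sigma]$ in the cone $\{q=0\}\subset\Lambda_\CC$, and the form $\sigma_t$ on $Y_t$ has class $t$. Put $\per_t(\alpha)=\int_\alpha\sigma_t$, and write $|t|$ for the distance to $o$.

\begin{definition}
A \emph{good sphere} is a holomorphic immersion $f:\PP^1\to Y$ with
\[ f^*T_Y\cong\mathcal O(2)\oplus\mathcal O^{2n-2}\oplus\mathcal O(-2). \]
A holomorphic disc $a$ \emph{crosses} $f$ if $a(\xi)=f(\eta)$ and $\sigma(a'(\xi),f'(\eta))\ne0$ for some $\xi,\eta$. We call these points the \emph{nodes}.
\end{definition}

The global sections of $f^*T_Y$ evaluate at $\eta$ onto the hyperplane $f'(\eta)^\perp$. Indeed, evaluation has rank $2n-1$, and $\sigma(\delta f,df)$ is a holomorphic one-form on $\PP^1$ for every section $\delta f$.

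\subsection{Holes and flux}
A \emph{Darboux ball} is an open subset of $\mathcal Y$ identified over $T$ with a ball in $\CC^{2n}$ times $T$, in which each $\sigma_t$ is the standard form. We shrink $T$ when necessary. Let $\mathcal A$ be the Banach space of bounded holomorphic maps $\{|\xi|<2\}\to\CC^{2n}$. Let $\mathcal P$ be the space of those on $\{|\xi|>1\}$ that vanish at infinity.

Consider a holomorphic map $u$ to $Y_t$ from the complement of finitely many discs in $\PP^1$. Each such \emph{hole} is $\{|\xi|\le1\}$ in a projective coordinate $\xi$, and we require $u$ to send its \emph{collar} $\{1<|\xi|<2\}$ into a chosen Darboux ball. There $u=a+P$ with $a\in\mathcal A$ and $P\in\mathcal P$. We call $a$ the \emph{disc} and $P$ the \emph{polar part} of the hole. If $P=0$, the hole can be filled. The \emph{flux} of the hole is
\[ \Phi(a,P)=\oint_{|\xi|=3/2}\sigma(P,da). \]
It is the integral along $u$ of the primitive $\frac12\sigma(x,dx)$ of $\sigma$. Filling the holes smoothly inside their balls gives a sphere, of class $\alpha$ say. Since $u^*\sigma_t=0$, Stokes' theorem gives
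\begin{equation}\label{eq:flux}
\sum_i\Phi(a_i,P_i)=\per_t(\alpha).
\end{equation}

\begin{lemma}\label{lem:block}
Let $f$ be a good sphere with $r\ge1$ chosen holes. At the last hole, fix $e\in\CC^{2n}$ with $\sigma(e,f'(0))\neq0$. There is a family of maps $u(t,z,P_1,\dots,P_r)$ to $Y_t$, holomorphic in $(t,z,P)\in T\times H^0(f^*T_Y)\times\mathcal P^r$ near $(o,0,0)$, with polar parts
\[ P_1,\ \dots,\ P_{r-1},\ P_r+\lambda e/\xi . \]
At $(o,0,0)$ it equals $f$, and its derivative in $z$ is the inclusion. The scalar $\lambda$ vanishes whenever $\sum\Phi(a_i,P_i)=\per_t[f]$.

Near any member of the family, one may open further small holes, in any Darboux balls, and prescribe small polar parts there.
\end{lemma}
\begin{proof}
The closed domain has a Stein neighborhood, so the graph of $f$ has a holomorphic tubular neighborhood over $T$ (see \cite{For}). Hence nearby maps are parametrized by a ball of bounded sections of $f^*T_Y$. Taking polar parts is holomorphic. Its derivative is a \v Cech differential, with kernel $H^0(f^*T_Y)$ and cokernel $H^1(f^*T_Y)\cong\CC$. The cokernel is detected by $\sum\oint\sigma(P_i,df)$, which is nonzero on $e/\xi$. The implicit function theorem gives the family. Under the stated flux condition, \eqref{eq:flux} reads $\lambda\Phi(a_r,e/\xi)=0$, so $\lambda=0$.

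After opening a new hole, the linearized problem is still an isomorphism. Indeed, sections with zero polar part there are the old sections, and every new polar part occurs because the old domain is Stein.
\end{proof}

Taking all $P_i=0$, we see that $f$ deforms without obstruction to every nearby $Y_t$ with $\per_t[f]=0$. In $Y$, its deformations sweep out near each point a smooth branch of a divisor, with tangent space $f'^\perp$. Crossing $f$ means meeting this branch transversally.

\subsection{Routes}
A \emph{route} from a disc $a^0\in\mathcal A$ is a sequence of good spheres $f_1,\dots,f_r$ such that $a^0$ crosses $f_1$ at some $|\xi|<1/2$ and $f_i$ crosses $f_{i+1}$. The two nodes on each sphere must be distinct, and $f_r$ carries a final hole away from its node. The \emph{class} of the route is $\beta=\sum[f_i]$.

\begin{proposition}\label{prop:route}
A route determines holomorphic maps
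\[ P=G(t,s,a,P')\in\mathcal P,\qquad a'=H(t,s,a,P')\in\mathcal A, \]
defined near $(o,0,a^0,0)$, with the following properties.
\begin{enumerate}
\item There is a bordered, possibly nodal, curve of genus zero in $Y_t$ with two collars. The first is $a+P$, where $\Phi(a,P)=s$, and the curve lies on the side of small $|\xi|$. The second surrounds the final hole and is $a'+P'+\lambda e/\xi$. We have $\lambda=0$ if $\Phi(a',P')=s+\per_t(\beta)$.
\item $G$ is divisible by $s$.
\item $H(o,0,a,0)$ is the disc of a good sphere close to $f_r$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose first that $r=1$. Open a hole on $f_1$ at its node, with coordinate $\eta$, in the Darboux ball of $a^0$. Let $b$ and $Q$ be its disc and polar part in the family of Lemma~\ref{lem:block}. Restrict $z$ to a subspace of dimension $2n-1$ on which evaluation at the node is injective.

If $a(\xi_0)=b(0)$, the formula $a(\xi)+b(\eta)-b(0)$ defines a holomorphic map on the neck $(\xi-\xi_0)\eta=\tau$. Its collars are $a+P$ and $b+Q$, where
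\begin{equation}\label{eq:neck}
P=b\Big(\frac{\tau}{\xi-\xi_0}\Big)-b(0),\qquad Q=a\Big(\xi_0+\frac\tau\eta\Big)-a(\xi_0).
\end{equation}
Moreover,
\[ \Phi(a,P)=-\Phi(b,Q)=\tau\big(2\pi i\,\sigma(b'(0),a'(\xi_0))+O(\tau)\big). \]
We solve $\Phi(a,P)=s$, the second equation in \eqref{eq:neck}, and $a(\xi_0)=b(0)$ for the unknowns $\tau$, $Q$ and $(z,\xi_0)$. In this order the linearization is triangular, and it is invertible because $a^0$ crosses $f_1$. When $s=0$ we get $\tau=0$, hence $P=0$. The other assertions follow from Lemma~\ref{lem:block}.

For longer routes, use the output disc of one sphere as the input of the next, with flux increased by the period of that sphere. The resulting equations have a unique small solution, since each $G$ vanishes identically at zero flux. All intermediate scalars $\lambda$ vanish by (1).
\end{proof}

\subsection{Tripods}
A \emph{tripod} based at $y_0$ is a good sphere $f$ with $f(0)=y_0$, called its \emph{root}, together with three routes starting from disjoint discs of $f$. We require that $0$ and the three nodes $\xi_1,\xi_2,\xi_3$ do not lie on a circle of $\PP^1$. Its class $r$ is the sum of the classes of all its spheres.

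\begin{proposition}\label{prop:tripod}
A tripod determines a holomorphic family of bordered curves of genus zero, with small parameters
\[ t,\qquad z\in\CC^{2n-1},\qquad s_1,s_2\in\CC,\qquad P_1,P_2,P_3\in\mathcal P. \]
The three final holes have collars $a_i+P_i+\lambda_ie_i/\xi$ and fluxes $s_1$, $s_2$ and $s_3=\per_t(r)-s_1-s_2$. If $u$ is the map on the root, then:
\begin{enumerate}
\item at $t=o$ and $s_1=s_2=0$, the map $u$ is a sphere independent of the $P_i$, and $z\mapsto u(0)$ parametrizes the branch swept out by $f$;
\item for each real line $\ell\subset\CC$, the derivative of $u(0)$ at the origin is a real isomorphism $\CC^{2n-1}\times\ell^2\to T_{y_0}Y$.
\end{enumerate}
\end{proposition}
\begin{proof}
Combine Lemma~\ref{lem:block} for the root with Proposition~\ref{prop:route} for the three routes, as in the preceding proof. This gives the family and (1).

For a first order variation of the fluxes, \eqref{eq:neck} shows that $\sigma(\delta u,df)$ is a meromorphic one-form with simple poles at the $\xi_i$ and residues $\delta s_i/2\pi i$. Its value at $0$ is therefore a nonzero constant times
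\[ \delta s_1(\xi_3^{-1}-\xi_1^{-1})+\delta s_2(\xi_3^{-1}-\xi_2^{-1}). \]
The two coefficients are linearly independent over $\RR$ by the circle condition. This supplies the direction normal to the branch.
\end{proof}

\section{The model manifold}\label{sec:model}
From now on, $X$ is as in Theorem~\ref{thm:main} and $\rho(X)<b_2(X)-2$. K3 surfaces of Picard number $20$ are treated at the end of the paper. The goals of this section are to choose $Y$ and to identify $X$ with deformations of $Y$.

Let $\sigma_X$ be the symplectic form of $X$. The plane spanned by its real and imaginary parts contains at most one rational line. If it contains one, rescale so that $v=\operatorname{Im}\sigma_X$ belongs to $\Lambda$. Otherwise put $v=0$. Let $\mathbf S\subset\mathbf G$ be the identity components of the stabilizers of $\sigma_X$ and $v$ in $\mathrm O(\Lambda_\RR)$, and put
\[ \Gamma=\Mon\cap\mathbf G,\qquad \Omega=\mathbf G\cdot\sigma_X. \]
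By Ratner's theorem, $\Gamma\mathbf S$ is dense in $\mathbf G$ \cite{Rat,Ver15,Ver17}.

If $v=0$, then $\Omega$ maps onto the period domain. Otherwise it consists of the periods with imaginary part $v$, and its image is totally real of maximal dimension. In both cases a very general point of $\Omega$ avoids any given countable union of proper complex analytic subsets of the period domain. The same holds after intersecting with the orthogonal complement of a sublattice of $v^\perp$.

\begin{definition}
A primitive lattice $N\subset\Lambda\cap v^\perp$ is \emph{sparse} if it has signature $(1,2)$, contains a nonzero isotropic vector, and has no vector with $-C_0\le q<0$.
\end{definition}

\begin{proposition}\label{prop:model}
There is a marked manifold $Y$, with period in $\Omega$ and sparse N\'eron--Severi lattice $N$, carrying a Lagrangian fibration $\pi:Y\to B$ of class $L$ such that:
\begin{enumerate}
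\item the monodromy on $H^1$ of the smooth fibers is Zariski dense in $\mathrm{Sp}_{2n}$;
\item $Y$ contains a good sphere whose class is proportional to $L$.
\end{enumerate}
\end{proposition}

\subsection{Sparse lattices}
\begin{lemma}\label{lem:sparse}
Periods with sparse N\'eron--Severi lattice are dense in $\Omega$. If $L\in\Lambda\cap v^\perp$ is primitive and isotropic, those whose lattice contains $L$ are dense in $\Omega\cap L^\perp$.
\end{lemma}
\begin{proof}
The lattice $\Lambda\cap v^\perp$ is indefinite of rank at least $6$, so its rational isotropic lines are dense among the real ones. It thus suffices to prove the second statement.

Choose a prime $p>C_0$ modulo which this lattice is nondegenerate of Witt index at least $3$. Extend $L$ to a basis $L,\bar x,\bar y$ of a totally isotropic subspace modulo $p$. Given a period in $\Omega\cap L^\perp$, choose two real $(1,1)$-classes that span with $L$ a space of signature $(1,2)$. Approximate their directions by integral lifts $x,y$ of $\bar x,\bar y$. The saturation $N$ of $\langle L,x,y\rangle$ has all squares divisible by $p$, so it is sparse. Now take a very general nearby point of $\Omega\cap N^\perp$.
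\end{proof}

Suppose that $\NS(Y)=N$ is sparse. By (K) and (T), a finite index subgroup of $\mathrm O(N)$ is realized by symplectic automorphisms acting trivially on $N^\perp$. By (L), each of the infinitely many isotropic rays in the closed positive cone defines a fibration $\pi:Y\to B$. The ray is fixed by an automorphism $g$ acting on $N$ as a nontrivial unipotent.

The smooth part of $\pi$ is a torsor under an abelian scheme \cite[Thm 3.1]{Kim}. After passing to a power, $g$ is the translation by a section of that scheme. In flat real coordinates on the fibers, the section becomes its \emph{Betti map} $\mathfrak b$, locally defined on $B$ with values in $\RR^{2n}$. This map is a local diffeomorphism outside a proper real analytic subset \cite{AV23,AC}.

In particular, all powers of $g$ have dense orbits on a very general fiber. A fiber of one fibration surjects onto the base of any other. Using two fibrations, we conclude that
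\begin{equation}\label{eq:orbits}
\text{almost every point of $Y$ has a dense orbit under these automorphisms.}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
We start with the standard fibration in each deformation type:
\begin{itemize}
\item a Weierstrass K3 surface with nodal fibers;
\item the Beauville--Mukai system of a general K3 surface of genus $n$;
\item the Debarre system of a general abelian surface of type $(1,n+1)$ \cite{Deb};
\item the intermediate Jacobian fibration of a general cubic fourfold \cite{LSV};
\item the fibration of OG6 over $|2\Theta|$ \cite{Rap}.
\end{itemize}
Its class $L$ has divisibility one. In codimension one on the base, the underlying curves or cubic threefolds acquire only nodes, so the monodromy is generated by powers of transvections. It is irreducible \cite[Lem 4.5]{Voi}. The vanishing cycles therefore span and cannot be split into two mutually orthogonal sets. Their squares generate $\mathfrak{sp}_{2n}$, which proves (1) for this example.

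Over a suitable component of the discriminant, the general fiber is an integral rank one degeneration. Its normalization is an immersed $\PP^1$-bundle over an abelian variety. A general ruling $f$ is an immersion, and its deformations sweep out a divisor $D_0$. Thus $f^*T$ is self-dual with at most one negative summand, and contains $\mathcal O(2)$ as a subbundle. It follows that $f$ is good. The class of a ruling is proportional to that of the divisor, as one sees by integrating $x(\sigma\bar\sigma)^{n-1}$ along the rulings for $x\in H^2$. Here $D_0$ is a pullback from the base, so (2) holds.

For the known types, $\Mon$ contains the Eichler transvections \cite{Mar,Mon,MR,Ono}. The class $L$ lies in a hyperbolic plane, so Eichler's criterion \cite{GHS} lets us change the marking to arrange $L\perp v$.

Consider the marked manifolds with $\NS=\ZZ L$ and $L$ nef. Their periods form a connected set, the complement of countably many hypersurfaces in a component of $L^\perp$. By (L), each has a neighborhood in $L^\perp$ over which there is a family of fibrations. Properties (1) and (2) are open. If they hold somewhere in such a neighborhood, they hold off a countable union of proper analytic subsets. For (1), this is because the monodromy group is locally constant off an analytic subset and can only drop on it. For (2), it follows from the properness of the components of the relative Douady space \cite{Fuj}.

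By connectedness, (1) and (2) hold at a very general period of this component of $L^\perp$. They therefore hold on a nonempty open subset of $\Omega\cap L^\perp$. Apply Lemma~\ref{lem:sparse}.
\end{proof}

\subsection{Identifications}
Fix this $Y$ and its family $\mathcal Y\to T$. Fix an ample class $h$ on $X$, and write
\[ H^{1,1}(X,\RR)=\NS(X)_\RR\oplus V. \]
The orthogonal summand $V$ is negative definite and nonzero. Call $\nu=h+\nu_0$ a \emph{boundary class} if $\nu_0\in V$ and $q(\nu)=0$.

\begin{proposition}\label{prop:identify}
Let $O\subset\Omega\cap T$ be nonempty and open, and let $c_t$ be a continuous family of $(1,1)$-classes in the positive cones of the $Y_t$, $t\in O$. Let $W\subset\mathcal Y$ be an open set meeting each of these $Y_t$. Given a nonempty open $U\subset X$ and a boundary class $\nu$, there are $t\in O$ and an isomorphism $\varphi:(X,\sigma_X)\to(Y_t,\sigma_t)$ such that $\varphi(U)$ meets $W$ and the ray of $\varphi^*c_t$ is as close as we wish to that of $\nu$.
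\end{proposition}
\begin{proof}
Choose $t'\in O$ with sparse N\'eron--Severi lattice. Let $\mathcal O\subset\mathbf G$ be a small neighborhood of an element taking $\sigma_X$ to $t'$. There is $x\in\mathbf S$ such that $\Gamma x$ meets $\mathcal O$. Let $u_r\subset\mathbf S$ be a unipotent one-parameter subgroup fixing $x^{-1}\nu$. Unipotent orbits in $\Gamma\backslash\mathbf G$ are recurrent \cite{Rat}. Hence, for arbitrarily large $r$, we can write $\gamma xu_r=y$ with $\gamma\in\Gamma$ and $y\in\mathcal O$. Then
\[ \gamma\sigma_X=y\sigma_X,\qquad \gamma^{-1}=xu_ry^{-1}. \]
As $r\to\infty$, the element $xu_r$ pushes compact subsets of the positive cone of $X$ toward the ray of $\nu$. We obtain $\gamma_k\in\Gamma$ with $t_k=\gamma_k\sigma_X\to t'$, such that $\gamma_k^{-1}$ pushes every compact family of positive $(1,1)$-classes on the $Y_{t_k}$ toward that ray.

A class in the positive cone near $\nu$ has ample projection to $\NS(X)_\RR$, so it is K\"ahler by (K). Hence (T) gives symplectic isomorphisms $\varphi_k:X\to Y_{t_k}$ for large $k$.

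These maps preserve volume. The set of accumulation points of the $\varphi_k(U)$ in $Y_{t'}$ therefore has positive measure. By \eqref{eq:orbits}, a symplectic automorphism of $Y_{t'}$ takes one of these points into $W$. Extend the automorphism to the universal deformation near $t'$, and compose it with $\varphi_k$ for a suitable large $k$.
\end{proof}

\section{Loops and tripods on the model}\label{sec:routes}
When $n>1$, good spheres move in families, and gluing errors in these moduli accumulate along a chain. We must correct the errors while keeping exact control of the homology class. The following proposition allows us to do both.

\begin{proposition}\label{prop:system}
There are a good sphere $f_0$ in $Y$, a compact neighborhood $\mathcal F$ of $f_0$ in the space of maps $\PP^1\to Y$, a fixed hole in $\PP^1$, and linearly independent curve classes $\beta_1,\beta_2,\beta_3\in N_\QQ$ with the following properties. Let $\mathcal K\subset\mathcal A$ be the compact set of discs of the members of $\mathcal F$ at this hole.
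\begin{enumerate}
\item From every $a\in\mathcal K$ and for each $i$, there is a route of class $\beta_i$ ending at the fixed hole of a sphere in the interior of $\mathcal F$. We call it a \emph{loop}.
\item There are $2n$ tripods based at one point $y_0$, whose roots have linearly independent tangent vectors $w_1,\dots,w_{2n}$ there. Their classes lie in $\mathcal L=\bigoplus\ZZ\beta_i$. All their routes end at the fixed hole of a sphere in the interior of $\mathcal F$.
\end{enumerate}
\end{proposition}

The rest of the section proves this. Let $g$ be the translation associated with $\pi$. Conjugating by an automorphism gives a second fibration $\pi'$, with translation $g'$ and a different isotropic ray.

Move the good sphere of Proposition~\ref{prop:model} by another automorphism. We may arrange that its class $\alpha$ is proportional to neither of these two rays, and that the divisor $D$ it sweeps out is not contained in the ramification locus of $(\pi,\pi')$. The class of $D$ is proportional to $\alpha$. Thus $D$ dominates both bases, and neither fibration contracts its spheres.

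\subsection{Twisting by translations}
Let $a$ be a disc with $a(0)$ in a smooth fiber $F$ of $\pi$, and put
\[ w(a)=d\mathfrak b\big(d\pi(a'(0))\big)\in\Lie F. \]
In flat coordinates, $g^k$ adds $k\mathfrak b$. Therefore
\begin{equation}\label{eq:twist}
g^{\pm k}a(\xi/k)=g^{\pm k}a(0)\pm w(a)\xi+o(1)\qquad(k\to\infty),
\end{equation}
uniformly for bounded $\xi$ and for $a$ in compact families. The linear term is complex linear because it is a limit of holomorphic maps. We say that $a$ is \emph{generic} at $0$ if the line $\CC w(a)$ has dense image in $F$.

\begin{lemma}\label{lem:generic}
Let $f_0$ be a very general sphere of $D$, and let $0$ and $\xi_*$ be nearby very general points of it.
\begin{enumerate}
\item Every sphere near $f_0$ is generic at a dense set of points.
\item Choose small hypersurfaces $H_0,H_*\subset B$ transversal to $\pi f_0$ at $0$ and $\xi_*$. Intersection with them gives a local isomorphism from the space of unparametrized spheres near $f_0$ to $H_0\times H_*$.
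\end{enumerate}
\end{lemma}
\begin{proof}
A very general fiber of $\pi$ has Mumford--Tate group $\mathrm{GSp}_{2n}$, and in particular is simple. The period map is generically finite \cite{Bak}, so the family is not isotrivial along $\pi f_0$. By Andr\'e's normality theorem \cite{And}, the monodromy along $\pi f_0$ is Zariski dense in $\mathrm{Sp}_{2n}$. The same is then true along every nearby sphere $f$.

Suppose a nonzero rational linear form in the Betti coordinates is constant along an open piece of $f$. By analytic continuation, so are all its monodromy conjugates. They span, so $\mathfrak b$ is constant along $f$, which is false. Hence, off countably many proper real analytic subsets, no such form vanishes on $\CC w$. This proves (1).

The form $\sigma$ identifies $T_bB$ with $(\Lie F)^\vee$. Since $TD=f'^\perp$, the map assigning $d\pi(f')$ to a point of $D\cap F$ is the Gauss map of this divisor. It is generically finite when $F$ is simple \cite{GH}. Thus the point and the direction in which $\pi f$ meets $H_0$ are local coordinates on the space of spheres. Replacing the direction by a second nearby point gives (2).
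\end{proof}

We work below near $f_0(0)$ and $f_0(\xi_*)$, where the branches of $D$ are transversal to the fibers.

\begin{lemma}\label{lem:transfer}
Let $f,f^\sharp$ be spheres near $f_0$ through points $y,y^\sharp$ of the same fiber $F$, and suppose $f$ is generic at $y$. Let $\mathcal N$ be a neighborhood of $f^\sharp$. For every $f_1$ sufficiently near $f$ and every sufficiently large $k$, there is a route $(g^kf_2,f_3)$ from $f_1$, with $[f_2]=\alpha$ and $f_3\in\mathcal N$. The bound on $k$ is uniform in $f_1$. The nodes on $f_1$ and $f_3$ can be required to lie arbitrarily near $y$ and $y^\sharp$.
\end{lemma}
\begin{proof}
Let $w$ be the dense direction defined by $f$ at $y$. It is transversal to $D\cap F$ at a dense set of points. Otherwise a component of that divisor would be invariant under the flow of $w$. Choose such a point near $y^\sharp$.

By density and compactness of $F$, there is $R$ such that every set
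\[ \{x+w\xi:1<|\xi|<R\},\qquad x\in F, \]
meets the branch of $D$ transversally near that point. This persists under small holomorphic perturbations. By \eqref{eq:twist}, if a pointed sphere $f_2$ is close enough to $(f,y)$ and $k$ is large, then $g^kf_2$ crosses a member of $\mathcal N$ away from the marked point.

Apply the same argument with $-w$ and with $y$ in place of $y^\sharp$. It shows that $g^{-k}f_1$ crosses such a pointed sphere $f_2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:system}(1)]
Take a small hole around $0$, away from $\xi_*$, and take $\mathcal F$ small. Given $f\in\mathcal F$, choose a generic point of $f$ very near $0$. By Lemma~\ref{lem:generic}(2), some sphere $f^\sharp$ near $f_0$ meets both the fiber through this point and the fiber through $f_0(\xi_*)$. Transfer from $f$ to a neighborhood of $f^\sharp$ by Lemma~\ref{lem:transfer}.

The fiber through a generic point of $f^\sharp$ sufficiently near $\xi_*$ meets a sphere in the interior of $\mathcal F$. A second transfer therefore takes us there. By compactness of $\mathcal F$, we obtain from every $a\in\mathcal K$ a route of class
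\[ 2\alpha+2g^k\alpha \]
for all $k$ beyond a common bound. Put $A=\log(g|_N)$. This class is $4\alpha+2kA\alpha+k^2A^2\alpha$, and $\alpha,A\alpha,A^2\alpha$ are independent because $q(\alpha,L)\neq0$. Three large values of $k$ give the $\beta_i$.
\end{proof}

\subsection{Constructing the tripods}
Choose $m_0>0$ that annihilates $(\Lambda^\vee\cap N_\QQ)/\mathcal L$. Choose $m_1>0$ such that $g^{m_1}$ and $g'^{m_1}$ act trivially on $\Lambda^\vee\cap N_\QQ$ modulo $m_0$.

The point $y_*=f_0(\xi_*)$ is very general in $D$. The two fibers through it are thus smooth, simple and transversal. Both Betti maps are local diffeomorphisms there, both translations have dense orbits, and $f_0$ is generic at $y_*$.

\begin{lemma}\label{lem:entry}
The point $y_*$ has a neighborhood $Y^\circ$ with the following property. Let $a$ be a disc with $a(0)\in Y^\circ$.
\begin{enumerate}
\item If $d\pi(a'(0))\ne0$, then for infinitely many $k\in m_1\ZZ_{>0}$ the disc crosses a sphere $g^kf$, with $[f]=\alpha$, at points tending to $0$. This sphere in turn crosses a member of the interior of $\mathcal F$, with a distinct node and away from the fixed hole.
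\item If $d\pi'(a'(0))\neq0$, the first assertion of (1) holds with $g'$ in place of $g$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F$ be the fiber of $\pi$ through $y_*$. Since $F$ is simple, we can choose finitely many points of $D\cap F$, arbitrarily near $y_*$, whose conormal directions span $(\Lie F)^\vee$. Every nonzero direction is then uniformly transversal to $D$ at one of them.

The orbit of $y_*$ under $g^{-m_1}$ is dense in $F$. If $a(0)$ is close enough to $y_*$, its orbit enters any prescribed small neighborhood of each chosen point. It does so infinitely often, since translations of tori are recurrent. Now \eqref{eq:twist} gives the first crossing, with $f$ near $f_0$ and the node on $f$ near $\xi_*$. The second crossing follows as in Lemma~\ref{lem:transfer}, because $f_0$ is generic at $y_*$. The proof of (2) is the same.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:system}(2)]
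Shrink $Y^\circ$ so that the two fibrations are transversal on it. Suppose fewer than $2n$ branches of divisors meet transversally at a point of $Y^\circ$. Their intersection contains an immersed disc, to which one part of Lemma~\ref{lem:entry} applies. This gives a further transversal branch at a nearby point. By induction we obtain $2n$ good spheres through a point $y_0\in Y^\circ$ whose branches are transversal. Their tangent vectors are independent.

Taking the exponents large ensures that $\pi$ contracts none of these spheres. On each, choose three points near $y_0$ that satisfy the circle condition. Lemma~\ref{lem:entry}(1) provides the three routes.

Every sphere used has class congruent to $\alpha$ modulo $\mathcal L$. We can lengthen a route by one sphere by repeating the first crossing in Lemma~\ref{lem:entry}(1). Make the number of spheres in each tripod divisible by $m_0$. Its class then belongs to $\mathcal L$.
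\end{proof}

\section{Density of rational curves}\label{sec:proof}
We now prove Theorem~\ref{thm:main}. We first show that arbitrarily many loops can be attached to a bordered curve, with estimates independent of their number. Then we join several tripods, coming from different identifications of $X$, and close all their ends.

\subsection{Uniform gluing}
By compactness of $\mathcal K$, finitely many loops suffice, and there are $\kappa>0$ and $C\geq1$ with the following property. If $a$ is within $\kappa$ of $\mathcal K$ and $i\in\{1,2,3\}$, one of these loops has class $\beta_i$ and is defined on the ball of radius $\kappa$ about $(o,0,a,0)$. On that ball, $G/s$, $H$ and their first derivatives are bounded by $C$, and $H(o,0,\cdot,0)$ takes values in $\mathcal K$. In particular,
\begin{equation}\label{eq:return}
\operatorname{dist}\big(H(t,s,a,P),\mathcal K\big)\le C(|t|+|s|+|P|).
\end{equation}

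Since the $w_l$ form a basis, there is $c_0>0$ with
\begin{equation}\label{eq:span}
\max_l|\sigma(w,w_l)|\ge 2c_0|w|\qquad\text{for all }w\in T_{y_0}Y.
\end{equation}
We will use the $2n$ tripod families in three ways:
\begin{enumerate}
\item[(a)] $u(0)=y$ is prescribed, and $s_1,s_2$ lie on a prescribed real line $\ell$;
\item[(b)] $z$ and the fluxes are prescribed;
\item[(c)] the fluxes are prescribed, and $u(0)$ is confined to a curve whose tangent $w$ satisfies $|\sigma(w,w_l)|\ge c_0|w|$.
\end{enumerate}
By Proposition~\ref{prop:tripod}, after shrinking $\kappa$, there is $K$ such that in all three cases the derivatives of the output discs with respect to $(P_1,P_2,P_3)$ are bounded by $K-1$. The bound is uniform in $\ell$ and in the curve.

Put $\theta=1/(4\max(2C,K))$. Next choose $M$ large, and then $\varepsilon>0$ small. With $E=C\theta^{-2}\varepsilon$, we require
\begin{equation}\label{eq:constants}
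2C/M+C\varepsilon\le\theta/4,\qquad 4E/M\le\varepsilon/4,\qquad E\ll\kappa .
\end{equation}
Measure pairs $x=(s,a)$ by $|x|=\max(M|s|,|a|)$.

Finally, shrink $T$ and choose a small neighborhood $W$ of $y_0$ in $\mathcal Y$ meeting every fiber. We require $|t|<\varepsilon$ and $3|\per_t(\beta_i)|<\varepsilon/4$. We also require that, in case (a) with $y\in W$, the three fluxes are at most $\varepsilon/4$, have derivatives at most $K/M$ in the $P_i$, and the output discs at $P_i=0$ are within $\varepsilon$ of $\mathcal K$. This is possible by Proposition~\ref{prop:tripod}(1): for $t=o$ and $y=y_0$, the fluxes vanish identically in the $P_i$.

A \emph{core} will mean one of the families of bordered curves constructed from tripods. It gives a map $A$ from the polar parts at its final holes, or \emph{ends}, to their pairs $(s,a)$. Attach to each end a finite sequence of loops, called its \emph{tail}. Number the successive holes of a tail by \emph{levels} $k$, beginning at an initial level $\le0$ and ending at a level $\le m$. The gluing equations are
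\begin{equation}\label{eq:system}
\begin{gathered}
x_{\rm initial}=A(P_{\rm initial}),\qquad P_{\rm final}=0,\\
x_{k+1}=\big(s_k+\per_t(\beta),\,H(t,x_k,P_{k+1})\big),\qquad P_k=G(t,x_k,P_{k+1}),
\end{gathered}
\end{equation}
where $G$, $H$ and $\beta$ belong to the loop in question. By Proposition~\ref{prop:route}, a solution is a connected bordered curve of genus zero. If all final fluxes vanish, the remaining scalars $\lambda$ vanish too, and the curve is compact after filling its holes.

Write \eqref{eq:system} as a fixed point equation for a map $\Psi$, and use the norm
\[ \|\delta\|_m=\max_k\,\theta^{k-m}\max\big(|\delta x_k|,\ \theta^{-1}|\delta P_k|\big). \]
Weighted contractions of this kind are familiar from invariant manifold theory.

\begin{lemma}\label{lem:contract}
Suppose $A$ is $K$-Lipschitz when each end of initial level $k$ has weight $\theta^k$. As long as the fluxes are at most $\varepsilon$, the map $\Psi$ is $\frac12$-Lipschitz.

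Given a solution whose discs at level $m$ are within $\kappa$ of $\mathcal K$, one can append loops of arbitrary classes $\beta_i$ to any of the tails ending there. The new solution differs from the old one at level $k$ by at most $2E\theta^{m+1-k}$, provided the equations are defined, with fluxes at most $\varepsilon$, on the corresponding balls.
\end{lemma}
\begin{proof}
If $\|\delta\|_m\le1$, then $|\delta x_k|\le\theta^{m-k}$ and $|\delta P_k|\le\theta^{m-k+1}$. The equation for the core has relative change at most $K\theta$. The equation for $x_{k+1}$ has relative change at most $4C\theta$.

Since $G$ is divisible by $s$, it is $(2C/M+C\varepsilon)$-Lipschitz in each of $x_k$ and $P_{k+1}$. The equation for $P_k$ thus has relative change at most $2(2C/M+C\varepsilon)/\theta$. All three bounds are at most $1/2$.

To append a loop, set $P_{m+1}=0$ and define $x_{m+1}$ by \eqref{eq:system}. Only the equation for $P_m$ fails, by at most $C\varepsilon$. This is an error at most $E$ in $\|\cdot\|_{m+1}$. Apply the contraction principle.
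\end{proof}

Over all subsequent extensions, a given variable moves by at most $4E$, and a flux by at most $\varepsilon/4$. By \eqref{eq:constants}, the chosen loops remain defined. By \eqref{eq:return}, each new disc is again within $O(E)$ of $\mathcal K$. We may therefore repeat the lemma indefinitely, provided we control the fluxes and stay in the domain of the core.

\subsection{Choosing the identifications}
The map $t\mapsto\per_t|_N$ is a submersion at $o$ from $\Omega$ to $\Hom(N,\CC)$ if $v=0$, and to $\Hom(N,\RR)$ otherwise. Hence there is a nonempty open $O\subset\Omega\cap T$ carrying a continuous family
\[ c_t\in\RR_{>0}\beta_1+\RR_{>0}\beta_2+\RR_{>0}\beta_3,\qquad \per_t(c_t)=0. \]
The $\beta_i$ lie in the closed positive cone of $Y$, so $c_t$ is a positive $(1,1)$-class on $Y_t$.

Let $U\subset X$ be nonempty and open. Choose boundary classes $\nu_1,\dots,\nu_J$ whose components in $V$ contain $0$ in the interior of their convex hull. Apply Proposition~\ref{prop:identify} to each in turn, shrinking $U$ each time. We obtain symplectic isomorphisms
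\[ \varphi_j:X\to Y_{t_j},\qquad t_j\in O,\qquad \varphi_j(U)\subset W, \]
such that the classes $c_j=\varphi_j^*c_{t_j}$ do not lie in $\NS(X)_\RR$ and satisfy
\begin{equation}\label{eq:balance}
\sum_j\mu_jc_j\in\NS(X)_\RR\qquad\text{for some }\mu_j>0.
\end{equation}
Let $\mathcal L_j$ and $\mathcal L_j^+$ be the pullbacks of $\mathcal L$ and $\sum_i\ZZ_{\ge0}\beta_i$. All periods are now periods of $\sigma_X$, and we denote them by $\per$.

\begin{lemma}\label{lem:periods}
The closure $\mathcal G_j$ of $\per(\mathcal L_j)$ contains a real line $\ell_j$. The subset $\per(\mathcal L_j^+)$ is dense in $\mathcal G_j$.
\end{lemma}
\begin{proof}
If $\per(\mathcal L_j)$ were discrete, the kernel of $\per$ on $\mathcal L_j\otimes\RR$ would be rational. It would then lie in $\NS(X)_\RR$, although it contains $c_j$. This proves the first assertion.

By Dirichlet approximation, there are lattice points arbitrarily far along, and arbitrarily close to, the ray of $c_j$. Their periods tend to zero and their three coordinates tend to infinity. Adding them to a given element of $\mathcal L_j$ proves the second assertion.
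\end{proof}

\subsection{Joining the tripods}
Fix $j$, a point of $U$, and one of the $2n$ tripods. Use it as a core in $Y_{t_j}\cong X$ in case (a), passing through that point, with the line $\ell_j$. Extend its three tails indefinitely by Lemma~\ref{lem:contract}. Choose the loops so that the coordinates of their partial sums stay within $1$ of those of a point on the ray of $c_j$. Then all fluxes stay below $3\varepsilon/4$.

The solutions converge at every level. We call the result a \emph{limit tripod}. Its root passes through the prescribed point. Its class $r_j$ belongs to $\mathcal L_j$, so its fluxes, at every level, belong to $\mathcal G_j$.

Construct a limit tripod for $j=1$, with root $u_1$ and $u_1(0)\in U$. Choose distinct points $\zeta_2,\dots,\zeta_J\ne0$ near $0$ at which $u_1$ is immersive and takes values in $U$. For $j\ge2$, use \eqref{eq:span} to select one of the $2n$ tripods that is uniformly transversal to $(\varphi_ju_1)'(\zeta_j)$. Construct its limit tripod in $Y_{t_j}$ through $u_1(\zeta_j)$, and call its root $u_j$. Because $W$ and $T$ are small, case (c) applies and
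\[ \sigma_X(u_1'(\zeta_j),u_j'(0))\ne0. \]

We make these $J$ tripods into a single core. By Lemma~\ref{lem:block}, open small holes at the $\zeta_j$ on the first root, and at $0$ on the other roots. Take the two holes at each intersection in a common Darboux ball of $X$, and join them by the neck \eqref{eq:neck}. Prescribe small fluxes $s_{j,0}$ at the new holes of the roots $j\ge2$, and put $s_{1,0}=-\sum_{j\ge2}s_{j,0}$. Prescribe also $z_1$ and the fluxes $s_{j,1},s_{j,2}$, near their limit values. Determine $s_{j,3}$ by
\begin{equation}\label{eq:corebalance}
s_{j,0}+s_{j,1}+s_{j,2}+s_{j,3}=\per(r_j).
\end{equation}
As in Proposition~\ref{prop:route}, the implicit function theorem solves for the neck parameters, the new polar parts, the positions of the nodes, and $z_2,\dots,z_J$. We obtain a core with $3J$ ends. It is defined for small $s_{j,0}$ and for polar parts near their limit values.

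When all $s_{j,0}$ vanish, the first tripod is in case (b) and is independent of the others. Each other tripod is in case (c). It depends on $z_1$ and on the polar parts of the first tripod with some Lipschitz constant $K'$, which may be very large. Choose $d$ with $K'\theta^d\le1/2$. Give the ends of the first tripod initial level $-d$, and all other ends initial level $0$. By continuity of derivatives, the core is then $K$-Lipschitz for the weights of Lemma~\ref{lem:contract}, on a fixed neighborhood of the limit data and for all sufficiently small $s_{j,0}$.

Truncate all the limit tails at a common level $m$. They satisfy \eqref{eq:system} for this core, except for the equations $P_m=0$. The error is at most $E$. Take $m$ so large that displacements of size $O(E)\theta^m$ at the initial levels stay in the domain of the core. Then the contraction principle gives a solution, and Lemma~\ref{lem:contract} allows all further extensions. \emph{With $m$ now fixed, the same holds after every sufficiently small change of the prescribed fluxes.}

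\subsection{Closing the ends}
Let $s_{j,i}^{(m)}\in\mathcal G_j$ be the limit fluxes at level $m$. Let $b_j\in\mathcal L_j$ be the sum of $r_j$ and the classes of all loops in the three truncated tails. Then
\[ \sum_{i=1}^3s_{j,i}^{(m)}=\per(b_j). \]
By Lemma~\ref{lem:periods}, choose $\chi_{j,1},\chi_{j,2}\in\mathcal L_j^+$ such that $-\per(\chi_{j,i})$ approximates $s_{j,i}^{(m)}$ as closely as needed.

By \eqref{eq:balance}, the vector $(\mu_jc_j)_j$ lies in the real span of the lattice
\[ \Big\{(\gamma_j)\in\bigoplus_j\mathcal L_j:\ \sum_j\gamma_j\in\NS(X)_\QQ\Big\}. \]
Dirichlet approximation gives elements $(\gamma_j)$ of this lattice arbitrarily far along, and arbitrarily close to, its ray. For such an element, each $\per(\gamma_j)$ is as small as needed, $\sum_j\per(\gamma_j)=0$, and
\[ \chi_{j,3}:=\gamma_j-b_j-\chi_{j,1}-\chi_{j,2}\in\mathcal L_j^+. \]
Set $s_{j,0}=\per(\gamma_j)$. Adjust $s_{j,1}$ and $s_{j,2}$ so that the fluxes at level $m$ become $-\per(\chi_{j,1})$ and $-\per(\chi_{j,2})$. By \eqref{eq:corebalance}, the third becomes $-\per(\chi_{j,3})$. These changes are arbitrarily small, so we still have a solution.

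\begin{proof}[Proof of Theorem~\ref{thm:main}]
Extend the tail $(j,i)$ by loops of total class $\chi_{j,i}$. Order them so that the coordinates of the partial sums stay within $1$ of those of a point on the segment $[0,\chi_{j,i}]$. The flux then stays within $\varepsilon/4$ of the segment joining its value at level $m$ to $0$. Hence Lemma~\ref{lem:contract} applies at every step.

All tails now end with flux zero. Filling their holes gives a holomorphic map from a compact nodal curve of genus zero to $X$. The first root has moved arbitrarily little, so it is nonconstant and meets $U$. Its component is a rational curve meeting $U$.

It remains to see that this curve sweeps out a divisor. Vary $z_1\in\CC^{2n-1}$, keeping the loops and fluxes fixed. By the implicit function theorem the compact curve persists. The contraction estimate and $K'\theta^d\le1/2$ bound the derivative in $z_1$ of the initial polar parts of the first tripod by a constant independent of $W$, $T$ and the tails. By Proposition~\ref{prop:tripod}(1), the derivative of $u_1(0)$ with respect to these polar parts is as small as we wish once $W$, $T$ and the $s_{j,0}$ are small. Thus $z_1\mapsto u_1(0)$ still has rank $2n-1$. These rational curves have bounded degree and $X$ is not uniruled. They therefore sweep out a uniruled divisor meeting $U$.

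Finally, let $X$ be a K3 surface of Picard number $20$. Shioda and Inose \cite[Thm 5 and its proof]{SI} show that $X$ has an elliptic fibration with a section of infinite order. This section generates a dense subgroup of a very general fiber \cite{AV23}. Its multiples are rational curves whose union is dense in $X$.
\end{proof}

\begin{thebibliography}{BMP25}
\bibitem[AC25]{AC} E. Amerik and S. Cantat, \emph{Parabolic automorphisms of hyperk\"ahler manifolds: orbits and Betti maps}, preprint, 2025.
\bibitem[And92]{And} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. \textbf{82} (1992).
\bibitem[AV17]{AV17} E. Amerik and M. Verbitsky, \emph{Morrison--Kawamata cone conjecture for hyperk\"ahler manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{50} (2017).
\bibitem[AV23]{AV23} E. Amerik and M. Verbitsky, \emph{Parabolic automorphisms of hyperk\"ahler manifolds}, J. Math. Pures Appl. \textbf{179} (2023).
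\bibitem[Bak25]{Bak} B. Bakker, \emph{A short proof of a conjecture of Matsushita}, Adv. Math. (2025).
\bibitem[BHT11]{BHT} F. Bogomolov, B. Hassett and Y. Tschinkel, \emph{Constructing rational curves on K3 surfaces}, Duke Math. J. \textbf{157} (2011).
\bibitem[BMP25]{BMP} P. Beri, G. Mongardi and G. Pacienza, \emph{Regenerations and applications}, Forum Math. Sigma (2025).
\bibitem[Bou01]{Bou} S. Boucksom, \emph{Le c\^one k\"ahl\'erien d'une vari\'et\'e hyperk\"ahl\'erienne}, C. R. Acad. Sci. Paris \textbf{333} (2001).
\bibitem[BT00]{BT} F. Bogomolov and Y. Tschinkel, \emph{Density of rational points on elliptic K3 surfaces}, Asian J. Math. \textbf{4} (2000).
\bibitem[CGL22]{CGL} X. Chen, F. Gounelas and C. Liedtke, \emph{Curves on K3 surfaces}, Duke Math. J. \textbf{171} (2022).
\bibitem[CL13]{CL} X. Chen and J. Lewis, \emph{Density of rational curves on K3 surfaces}, Math. Ann. \textbf{356} (2013).
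\bibitem[CMP24]{CMP} F. Charles, G. Mongardi and G. Pacienza, \emph{Families of rational curves on holomorphic symplectic varieties and applications to 0-cycles}, Compos. Math. \textbf{160} (2024).
\bibitem[Deb99]{Deb} O. Debarre, \emph{On the Euler characteristic of generalized Kummer varieties}, Amer. J. Math. \textbf{121} (1999).
\bibitem[EM26]{EM} P. Engel and M. Mauri, \emph{Hyperk\"ahler SYZ conjecture}, arXiv:2610.12277.
\bibitem[For17]{For} F. Forstneri\v c, \emph{Stein manifolds and holomorphic mappings}, 2nd ed., Springer, 2017.
\bibitem[Fuj78]{Fuj} A. Fujiki, \emph{Closedness of the Douady spaces of compact K\"ahler spaces}, Publ. Res. Inst. Math. Sci. \textbf{14} (1978).
\bibitem[GH79]{GH} P. Griffiths and J. Harris, \emph{Algebraic geometry and local differential geometry}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{12} (1979).
\bibitem[GHS09]{GHS} V. Gritsenko, K. Hulek and G. K. Sankaran, \emph{Abelianisation of orthogonal groups and the fundamental group of modular varieties}, J. Algebra \textbf{322} (2009).
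\bibitem[Kim21]{Kim} Y.-J. Kim, \emph{The dual Lagrangian fibration of known hyper-K\"ahler manifolds}, arXiv preprint, 2021.
\bibitem[KLV14]{KLV} L. Kamenova, S. Lu and M. Verbitsky, \emph{Kobayashi pseudometric on hyperk\"ahler manifolds}, J. Lond. Math. Soc. \textbf{90} (2014).
\bibitem[LL12]{LL} J. Li and C. Liedtke, \emph{Rational curves on K3 surfaces}, Invent. Math. \textbf{188} (2012).
\bibitem[LSV17]{LSV} R. Laza, G. Sacc\`a and C. Voisin, \emph{A hyper-K\"ahler compactification of the intermediate Jacobian fibration associated with a cubic 4-fold}, Acta Math. \textbf{218} (2017).
\bibitem[Mar11]{Mar} E. Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, Complex and differential geometry, Springer, 2011.
\bibitem[Mat16]{Mat} D. Matsushita, \emph{On deformations of Lagrangian fibrations}, K3 surfaces and their moduli, Birkh\"auser, 2016.
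\bibitem[MM83]{MM} S. Mori and S. Mukai, \emph{The uniruledness of the moduli space of curves of genus 11}, Lecture Notes in Math. 1016, Springer, 1983.
\bibitem[Mon16]{Mon} G. Mongardi, \emph{On the monodromy of irreducible symplectic manifolds}, Algebr. Geom. \textbf{3} (2016).
\bibitem[MR21]{MR} G. Mongardi and A. Rapagnetta, \emph{Monodromy and birational geometry of O'Grady's sixfolds}, J. Math. Pures Appl. \textbf{146} (2021).
\bibitem[OA26]{OA} OpenAI, \emph{Every complex K3 surface is Oka}, preprint, 2026.
\bibitem[Ono22]{Ono} C. Onorati, \emph{On the monodromy group of desingularised moduli spaces of sheaves on K3 surfaces}, J. Algebraic Geom. \textbf{31} (2022).
\bibitem[Ran95]{Ran} Z. Ran, \emph{Hodge theory and deformations of maps}, Compositio Math. \textbf{97} (1995).
\bibitem[Rap07]{Rap} A. Rapagnetta, \emph{Topological invariants of O'Grady's six dimensional irreducible symplectic variety}, Math. Z. \textbf{256} (2007).
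\bibitem[Rat91]{Rat} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. \textbf{63} (1991).
\bibitem[SI77]{SI} T. Shioda and H. Inose, \emph{On singular K3 surfaces}, Complex analysis and algebraic geometry, Iwanami Shoten, 1977.
\bibitem[Ver13]{Ver13} M. Verbitsky, \emph{Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds}, Duke Math. J. \textbf{162} (2013).
\bibitem[Ver15]{Ver15} M. Verbitsky, \emph{Ergodic complex structures on hyperk\"ahler manifolds}, Acta Math. \textbf{215} (2015).
\bibitem[Ver17]{Ver17} M. Verbitsky, \emph{Ergodic complex structures on hyperk\"ahler manifolds: an erratum}, arXiv:1708.05802.
\bibitem[Voi18]{Voi} C. Voisin, \emph{Torsion points of sections of Lagrangian torus fibrations and the Chow ring of hyper-K\"ahler manifolds}, Geometry of moduli, Springer, 2018.
\end{thebibliography}
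\end{document}
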